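\documentclass[11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\ef}{{\sf ef}}
\newcommand{\pf}{\noindent{\sc Proof.} }
\newcommand{\eop}{\ \ \ $\Box$ \medskip}

\title{The word problem and the Dehn function of the Brin-Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Birget showed that the Brin-Thompson group $nV$ has a {\sf coNP}-complete
word problem when $n\ge2$. We prove that for $n\ge3$ the problem is complete
for co-nondeterministic linear time, whereas for $2V$ it is decidable in
space $O(\sqrt{N\log N})$. We also prove, without any complexity hypothesis,
that the Dehn function of $2V$ is exponential. For $n\ge3$, the Dehn function
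of $nV$ is polynomially equivalent to the length of Extended Frege proofs.
\end{abstract}

\section{Introduction}

For each $n\ge1$, Brin \cite{Brin1} defined a group $nV$ acting on the $n$th
power of Cantor space; $1V$ is Thompson's group $V$. These groups are simple
\cite{Brin3} and finitely presented \cite{HM}.

Birget \cite{BinV} proved that the word problem of $nV$ is
{\sf coNP}-complete for all $n\ge2$. He deduced that the Dehn function
$\delta_{nV}$ is not polynomially bounded, provided
${\sf NP}\ne{\sf coNP}$. Later he extended the completeness to the groups
$nG_{k,1}$ \cite{BinG}. Zaremsky \cite{Zar} lists the Dehn functions of the
groups $nV$, $n\ge2$, as unknown. For $V$ the Dehn function is polynomially
bounded \cite{Guba}, and in fact at most sextic \cite{Lor}.

Polynomial-time reductions do not distinguish between the dimensions
$n\ge2$. The following results do. The length of the input word is $N$, and
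machines are multitape Turing machines.

\begin{thm}\label{Tlin}
For $n\ge3$, the word problem of $nV$ over any finite generating set is
complete for ${\sf coNTime}(O(N))$ under linear-time many-one reductions.
\end{thm}

\begin{thm}\label{Tsqrt}
The word problem of $2V$ is decidable in deterministic space
$O(\sqrt{N\log N})$, hence in time $2^{O(\sqrt{N\log N})}$. Unsatisfiability
of 3-CNF formulas with $m$ clauses reduces to it in polynomial time, with
words of length $O(m^2)$.
\end{thm}

\begin{thm}\label{Texp}
We have $\delta_{2V}(N)=2^{\Theta(N)}$. For every $n$ we have
$\delta_{nV}(N)\le2^{O(N)}$.
\end{thm}

Let $\ef(m)$ be the least number such that every tautology of size $\le m$
has an Extended Frege proof \cite{CR} of size $\le\ef(m)$.

\begin{thm}\label{Tef}
For every $n\ge3$ there is a polynomial $p$ such that for all $N$ and $m$,
\[ \delta_{nV}(N)\le p\big(N+\ef(p(N))\big),\qquad
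   \ef(m)\le p\big(m+\delta_{nV}(p(m))\big). \]
\end{thm}

\noindent Remarks on the theorems:

By Theorem \ref{Tlin} and \cite{PPST}, the word problem of $nV$ for $n\ge3$
is not decidable in deterministic linear time.

The exponent $1/2$ in Theorem \ref{Tsqrt} is optimal unless 3-SAT can be
solved in time $2^{O(m^{1-\epsilon})}$ for some $\epsilon>0$. We do not claim
that the logarithm is optimal. We base no bound on the exponential time
hypothesis, since recent preprints refute it \cite{ETH} and simulate
nondeterministic time $T$ in deterministic time $2^{o(T)}$ \cite{SS}.

Theorem \ref{Texp} removes the hypothesis ${\sf NP}\ne{\sf coNP}$ from
Birget's lower bound for $\delta_{2V}$, and makes that bound sharp. It also
shows that $V$ and $2V$ are not quasi-isometric.

For $n\ge3$, Theorem \ref{Tef} replaces Birget's hypothesis by one that is
necessary and sufficient: $\delta_{nV}$ is polynomially bounded iff Extended
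Frege is polynomially bounded. We do not decide which alternative holds; this
is a central open problem of proof complexity. The closest result we know is
that of Kraj\'{\i}\v{c}ek \cite{Kra}, who relates Extended Frege proofs to
rewriting of ordinary circuits.

\bigskip

\noindent{\bf Overview:} Section 2 describes $nV$ by stack operations.
Section 3 gives the algorithms for Theorems \ref{Tlin} and \ref{Tsqrt}, and
section 4 gives the reductions. Theorem \ref{Texp} is proved in section 5,
and Theorem \ref{Tef} in section 6.

\bigskip

\noindent{\bf Summary of notations:}

\noindent -- $A=\{0,1\}$; \ $nA^*$, $nA^k$ and $X=nA^\omega$ are $n$-fold
cartesian powers;

\noindent -- $|u|=(|u_1|,\ldots,|u_n|)$ for $u\in nA^*$; tuples are
concatenated coordinatewise;

\noindent -- a bitstring $y$ is identified with the tuple $(y,\e,\ldots,\e)$;

\noindent -- $A_{\e,n}$, \ the tuples consisting of a single bit in some
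coordinate; $\bar a$ is $a$ with that bit complemented;

\noindent -- $w_t=\gamma_t\ldots\gamma_1$ for a word
$w=\gamma_N\ldots\gamma_1$; words act from right to left.

\section{Definition of {\boldmath $nV$} based on stacks}

We view the coordinates of $x\in X$ as stacks, with the first bit on top. A
tuple $u\in nA^*$ determines the {\em box} $[u]=uX$; we also call $u$ itself
a box. A {\em code} is a finite set of boxes that partition $X$ (a maximal
joinless code in \cite{BinV}). A map $g$ {\em carries} $u$ to $u'$ if
$g(ux)=u'x$ for all $x\in X$. The group $nV$ consists of the maps that carry
the boxes of one code bijectively to the boxes of another. Such a bijection
is a {\em table}.

Generating sets $\Gamma$ are finite and closed under inverse. We fix a table
for each generator, and let $c\ge1$ bound the lengths of all strings in these
tables. If all coordinates of $u$ have length $\ge cN$, then any word of
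length $N$ carries $u$, letter by letter, to some box.

We regard $V$ as the subgroup acting on stack 1, with a generating set
$\Gamma_V$. The element $\nu\in V$ complements the top bit. For $2\le i\le n$
the {\em shift} $\sigma_i$ moves the top bit of stack $i$ onto stack 1; we
put $\sigma_1=1$. The element $\theta_u(g)$ maps $ux$ to $u\,g(x)$ and fixes
all points outside $[u]$. The transposition $(u\ v)$ of disjoint boxes
exchanges $ux$ and $vx$.

\begin{lem}\label{ext}{\bf (extension).}
Let $u_1,\ldots,u_s$ and $v_1,\ldots,v_s$ be two families of pairwise
disjoint boxes, neither covering $X$. Then some element of $nV$ carries each
$u_j$ to $v_j$.
\end{lem}
\pf Partition both complements into boxes, and split boxes until the two
numbers agree. \eop

A {\em parse tree} is a finite binary tree of tuples with root
$(\e,\ldots,\e)$, in which the children of an interior vertex $u$ are $ua$
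and $u\bar a$ for some $a\in A_{\e,n}$. Its leaves form a code. Not every
code has a parse tree.

\begin{lem}\label{trees}{\bf (parse trees).}
{\rm(1)} If a code $P$ has a parse tree and refines the set of leaves of a
parse tree $S$, then $P$ has a parse tree extending $S$.

{\rm(2)} Every element of $nV$ has a table both of whose codes have parse
trees.
\end{lem}
\pf (1) Suppose all elements of $P$ are non-empty in coordinate $i$, and $a$
is a bit in that coordinate. Then $\{x:ax\in P\}$ has a parse tree. Indeed,
if the root of the tree of $P$ splits coordinate $i$, take a subtree;
otherwise apply induction to the two subtrees and recombine them. Now use
this fact at each vertex of $S$, from the root down.

(2) Refine the domain code to some $nA^k$, and then refine the image code to
some $nA^{k'}$. The second step subdivides each box of $nA^k$ uniformly. \eop

The {\em area} of a trivial word, over a finite presentation, is the least
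number of conjugates of relators and their inverses whose product is freely
equal to it. The Dehn function is the largest area of a trivial word of
length $\le N$. Our statements do not depend on the presentation. We use the
following facts about $V$: its Dehn function is polynomially bounded
\cite{Guba}, and its word length and table size are polynomially related
\cite[Thm.\ 3.8]{BiT}.

We apply a fixed endomorphism, such as $\theta_0$ or $\theta_1$, to words by
substituting a fixed word for each letter. We let $\theta_0$ and $\theta_1$
send words over $\Gamma_V$ to words over $\Gamma_V$. A substitution
multiplies lengths and areas by at most a constant. If two substitutions have
commuting images, or are conjugate by a fixed element, then the corresponding
relations between words have at most quadratic area. We say that such
relations hold {\em letterwise}.

\section{Upper bounds for the word problem of {\boldmath $nV$}}

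\begin{lem}\label{inlin}
The word problem of $nV$ belongs to ${\sf coNTime}(O(N))$.
\end{lem}
\pf A word $w$ of length $N$ is non-trivial iff it carries some
$u\in nA^{cN}$ to a box other than $u$. Guess $u$, keep a copy, and put its
coordinates on $n$ tapes used as stacks. Each generator is then applied in
constant time. \eop

For $n=2$ we use the planarity of two-stack computations. The next lemma is
in the spirit of Paterson's simulation of one-tape machines \cite{Pat}. It
relies on the separator theorem \cite{LT}: the vertices of a planar graph on
$s$ vertices can be partitioned into $Z,S_1,S_2$, with $|Z|\le\sqrt{8s}$,
$|S_i|\le2s/3$, and no edge between $S_1$ and $S_2$.

\begin{lem}\label{planar}{\bf (two stacks).}
Consider a nondeterministic two-stack machine whose states and symbols have
$O(\log N)$ bits. Each step does at most one push or pop, and the legality of
a step can be tested in space $O(\log N)$. Let $M\le N^{O(1)}$. Then space
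$O(\sqrt M\log N)$ suffices to decide whether there is a run of $M$ steps
between two given states that starts and ends with empty stacks.
\end{lem}
\pf We give each time $t\le M$ a label of $O(\log N)$ bits. It contains the
step taken. For each stack it contains a pointer before the step and a
pointer after it, meant to be the time at which the top symbol was pushed (0
for an empty stack). For a push or a pop it also contains a partner time. The
label {\em names} the adjacent times and the partner. We impose the following
conditions.

\smallskip
\noindent -- Every step is legal. The first and last states are the given
ones, with pointers 0. The state and pointers after time $t$ are those before
time $t+1$.

\noindent -- A push at time $t$ sets the pointer of its stack to $t$. The
partner of a pop is the current pointer of its stack, which is non-zero.
Pointers of untouched stacks do not change.

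\noindent -- Partners name each other. They are a push and a later pop of the
same symbol on the same stack. The pointer after the pop is the pointer
before the push.
\smallskip

\noindent By induction on $t$, the pointers have their intended meaning, so
these labelings correspond to the runs. Join each time to the times it names.
The resulting graph is planar: put the times on a line, with the arcs of one
stack above it and the arcs of the other stack below it.

We define a procedure ${\sf Test}(S,F)$, where $F$ is a set of labeled times
and $S$ is a union of maximal intervals of unlabeled times. It accepts if $S$
is empty. Otherwise it tries all partitions $S=Z\cup S_1\cup S_2$ that obey
the size bounds of the separator theorem and have no time of $S_1$ adjacent
to a time of $S_2$. For each it tries all labelings of $Z$. It accepts if,
for some choice, the labels of $Z$ name only times in $S\cup F$, all
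conditions within $F\cup Z$ hold, and both calls ${\sf Test}(S_i,F\cup Z)$
accept.

If a run exists, then ${\sf Test}(\{1,\ldots,M\},\varnothing)$ accepts, by
the separator theorem. Conversely, an accepting recursion tree labels every
time exactly once. If $t$ names $t'$, the two are labeled on a common branch,
so the conditions between them have been checked.

A branch has depth $O(\log M)$ and labels
$O(\sum_j\sqrt{(2/3)^jM})=O(\sqrt M)$ times. Each set $S$ on it is described
by one bit for each of $O(\sqrt M)$ intervals. This gives the space bound.
\eop

\begin{pro}\label{space}
The word problem of $2V$ is decidable in space $O(\sqrt{N\log N})$.
\end{pro}
\pf Put $L=\lceil\log N\rceil$ and $B=cL$. Cut $w$ into
$M_0=\lceil N/L\rceil$ factors of length $\le L$. We describe a two-stack
machine that guesses $u\in2A^{B(M_0+1)}$ and applies $w$ to it. Each
coordinate is kept as a buffer of length in $[B,2B)$, stored in the state,
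followed by blocks of $B$ bits on a stack. A factor of $w$ acts on the
buffers alone and leaves them with lengths in $[0,3B)$. One push or pop per
stack restores the format.

The state also holds the time and the two stack heights. While guessing $u$,
the machine records one position of $u$ and the bit at that position, as in
\cite{LS}. At the end it empties the stacks. It accepts if a length has
changed or the recorded position holds a different bit. With idle steps
added, this takes a prescribed number $M=O(M_0)$ of steps. An accepting run
exists iff $w\ne1$, and Lemma \ref{planar} applies. \eop

\section{Completeness of the word problem of {\boldmath $nV$}}

The first lemma uses commutators in the manner of Barrington \cite{Bar}, and
the second uses Bennett's history tape \cite{Ben}.

\begin{lem}\label{inter}{\bf (intersection test).}
Fix boxes $u_1,\ldots,u_s$. From words $g_1,\ldots,g_s$ one can compute, in
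linear time, a word that is trivial iff $\bigcap_jg_j^{-1}[u_j]=\varnothing$.
\end{lem}
\pf The prefixes $0,10,11$ identify $X$ with three copies of $X$. For a
clopen set $U$ and $\pi\in S_3$, let $\pi_U\in nV$ permute the three copies
of each point of $U$ by $\pi$, and fix the other points. With
$\bar g=\theta_0(g)\theta_{10}(g)\theta_{11}(g)$ we have
\[ \bar g^{-1}\pi_U\,\bar g=\pi_{g^{-1}U},\qquad
   [\pi_U,\pi'_{U'}]=[\pi,\pi']_{U\cap U'}. \]
The commutator of a 3-cycle and a transposition is a 3-cycle. So an iterated
commutator of $s$ such elements is a 3-cycle over the intersection. \eop

An {\em instruction} acts on a finite state and on the stacks
$1,\ldots,n-1$. It is given by finitely many rules $(q,px)\mapsto(q',p'x)$
whose domains partition the configurations; it need not be injective. A
{\em program} is a sequence of instructions from a fixed finite set. It
accepts $x\in X$ if it leads from the start state to the accepting state.

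\begin{lem}\label{hist}{\bf (history).}
There is a fixed box $u$ such that from any program one can compute, in
linear time, a word $g$ with the following property: $g(0x)\in[u]$ iff the
program accepts $x$.
\end{lem}
\pf Write the state on top of stack 1, using a prefix code in which the start
state is $0$ and one codeword is unused. Let $u$ be the accepting state. Make
each rule push its own name, in a fixed-length encoding, onto stack $n$. The
images of the rules of an instruction are now disjoint. By Lemma \ref{ext},
each instruction extends to an element of $nV$. \eop

\noindent{\bf Proof of Theorem \ref{Tlin}:} Membership is Lemma \ref{inlin}.
For hardness we check the stacks of a machine one at a time, following Book
and Greibach \cite{BG}.

Let a language be accepted in nondeterministic linear time. Replace each tape
by two stacks. We may assume that on input $z$ the machine reads $z$ during
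its first $|z|$ steps, and that accepting runs have exactly $T$ steps, where
$T$ is a linear function of $|z|$. A transition specifies two states, an
input symbol or a blank, and one operation for each stack: push a given
symbol, pop a given symbol, or do nothing. Encode transitions by bit blocks
of a fixed length.

Each of the following programs reads $T$ blocks from stack 1. Program 0
checks that the blocks are transitions, that their states form an accepting
sequence, and that their input symbols spell $z$ followed by blanks. Its
$t$th instruction depends on the $t$th symbol of $z$. Program $j\ge1$ puts a
bottom marker on stack 2 and performs there the operations prescribed for the
$j$th stack of the machine. It rejects if a pop is impossible.

Since $n\ge3$, stack $n$ is free for the history. The input $z$ is accepted
iff some point is accepted by all these programs, and their number is fixed.
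Apply Lemmas \ref{hist} and \ref{inter}, with $[0]$ as one of the sets to be
intersected. \eop

\noindent{\bf Proof of Theorem \ref{Tsqrt}:} The algorithm is Proposition
\ref{space}. Given a formula, use one bit of stack 1 for each of its $3m$
occurrences of variables. One program checks that the bits of each variable
agree, when the occurrences are sorted by variable. A second program checks
the clauses, when the occurrences are sorted by clause. Both use only stack 1
and the history.

The permutation between the two orders is performed by bubble sort, in $O(m)$
sweeps. Each sweep is a word of length $O(m)$ in $\sigma_2^{\pm1}$ and the
exchange of the top two bits. Let this permutation, acting below the leading
$0$, precede the word of the second program. Now apply Lemma \ref{inter} as
before. \eop

\section{The Dehn function of {\boldmath $2V$} is exponential}

\subsection{The lower bound}

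We assign to each trivial word an integer vector whose $\ell^1$-norm bounds
the area from below; compare Gersten \cite{Ger}. Let $\sigma=\sigma_2$, and
let $\nu'$ complement the top bit of stack 2. Assume that
$\sigma,\nu,\nu'\in\Gamma$.

\begin{pro}\label{lower}
The word $w=(\nu'\,\sigma^k\,\nu\,\sigma^{-k})^2$ is trivial in $2V$, and its
area is at least $2^k/C$ for a constant $C$ and all $k\ge1$.
\end{pro}
\pf The word $\sigma^k\nu\sigma^{-k}$ complements bit $k+1$ of stack 1, so
$w$ is trivial.

The group acts by composition on the set of injective maps $e:X\to X$. Call
$e$ {\em standard} if it is $\iota_u:x\mapsto ux$ for some $u\in2A^*$. Put
$\phi(\iota_u)=1$ if $|u_1|\le|u_2|$, and $\phi(\iota_u)=0$ otherwise. For
$\gamma\in\Gamma$ let $\eta(e,\gamma)=\phi(\gamma e)-\phi(e)$ if both $e$ and
$\gamma e$ are standard, and $\eta(e,\gamma)=0$ otherwise. For a word
$x=\gamma_N\ldots\gamma_1$ define
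\[ I_x(e)=\sum_{t=1}^N\eta(\gamma_{t-1}\ldots\gamma_1e,\ \gamma_t). \]
Since $\eta(\gamma e,\gamma^{-1})=-\eta(e,\gamma)$, the function $I_x$ is
invariant under free reduction. For trivial words $x,y$ and any word $z$ we
have $I_{xy}=I_x+I_y$ and $I_{z^{-1}xz}(e)=I_x(ze)$. Hence $\|I_w\|_1$ is at
most the area of $w$ times the largest norm $\|I_r\|_1$ of a relator.

We show that this norm is finite. Let $r$ have length $\ell$, and suppose
$I_r(e)\ne0$. Then the trajectory of $e$ around $r$ has a step between two
standard maps with different values of $\phi$. Let $\iota_u$ be one of them.
A generator that carries one box to another changes each length by at most
$c$, so $|u_1|$ and $|u_2|$ differ by at most $2c$. If both lengths were
$\ge c\ell$, the whole trajectory would be standard, and the sum $I_r(e)$
would telescope to 0. So both lengths are less than $c\ell+2c$. This leaves
finitely many possibilities for $u$, and hence for $e$.

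Now follow $e=\iota_{(y,\e)}$ along $w$, for $y\in A^k$. During the first
factor $\sigma^{-k}$ the map stays standard and becomes
$\iota_{(\e,y^{\rm rev})}$. These steps contribute 1. The letter $\nu$ turns
it into $\iota_{(\e,y^{\rm rev})}\circ\nu$. From then on the maps have the
forms $\iota_v\circ\nu$, then $\iota_v\circ\nu'\nu$, and then
$\iota_v\circ\nu'$, until the last letter restores $e$. None of these is
standard, so the remaining steps contribute 0. Thus $I_w(e)=1$ for $2^k$
different maps $e$. \eop

\subsection{The upper bound}

Here $n$ is arbitrary. We make Brin's normal form \cite{Brin1} quantitative.
For a parse tree $T$ we define a word $F_T$. It is empty if $T$ has one
vertex. If the root splits coordinate $i$, with subtrees $T_0$ and $T_1$,
then
\[ F_T=\theta_0(F_{T_0})\ \theta_1(F_{T_1})\ \sigma_i. \]
The word $F_T$ carries each leaf $p$ to the bitstring $\pi_T(p)$ that
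describes the path to $p$. So, by Lemma \ref{trees}(2), every element of $nV$
has the form $F_{T'}^{-1}vF_T$ with $v\in V$. For a non-empty bitstring $y$,
$\theta_y(\sigma_i)$ is conjugate to $\theta_0(\sigma_i)$ by an element of
$V$. Hence we may take
\begin{equation}\label{gens}
\Gamma=\Gamma_V\cup\{\sigma_i^{\pm1},\ \theta_0(\sigma_i)^{\pm1}:
2\le i\le n\},
\end{equation}
with tables that have parse trees and involve only the stacks concerned.

For trees of depth $\le d$ we have $|F_T|\le2^{O(d)}$. In this subsection,
$x\sim y$ means that $xy^{-1}$ has area $\le2^{O(d)}$.

\begin{lem}\label{graft}
Fix $g\in nV$ and parse trees $S,S'$ such that $g$ carries the leaves of $S$
to the leaves of $S'$. Let $v$ be a word over $\Gamma_V$ for
$F_{S'}gF_S^{-1}$. Form $T$ and $T'$ by attaching the same tree $T_p$ at the
leaf $p$ of $S$ and at the corresponding leaf of $S'$. Then
$F_{T'}\,g\sim vF_T$.
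\end{lem}
\pf Boundedly many letterwise commutations give
$F_T\sim\big(\prod_p\theta_{\pi_S(p)}(F_{T_p})\big)F_S$, and similarly for
$T'$. Conjugation by $v$ turns the first product into the second, letterwise.
Finally, $F_{S'}g=vF_S$ is a fixed relation. \eop

\begin{lem}\label{same}
If $T$ and $T'$ are parse trees of the same code, then $F_{T'}\sim vF_T$ for
a word $v$ over $\Gamma_V$ of length $\le2^{O(d)}$.
\end{lem}
\pf We use induction on $d$. If the two roots split the same coordinate,
apply the induction hypothesis to both pairs of subtrees. Then apply
$\theta_0$ and $\theta_1$, and commute letterwise.

Suppose the roots split coordinates $i\ne j$. Then the code refines the
four-element code obtained by splitting both coordinates. By Lemma
\ref{trees}(1) it has two further parse trees, one splitting $i$ and then
$j$, the other splitting $j$ and then $i$, with the same four subtrees. These
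two are compared by Lemma \ref{graft}, with $g=1$. They are compared with $T$
and $T'$ by the first case.

The length $L(d)$ of $v$ satisfies $L(d)\le C\,L(d-1)+C$. The area $E(d)$
therefore satisfies $E(d)\le C\,E(d-1)+2^{O(d)}$. \eop

\noindent{\bf Proof of Theorem \ref{Texp}:} The lower bound is Proposition
\ref{lower}. Let $w$ be a trivial word of length $N$. Put $P_0=nA^{cN}$ and
$P_t=w_t(P_0)$, so $P_N=P_0$. Each $P_{t-1}$ refines the domain code of
$\gamma_t$. By Lemma \ref{trees}(1) and induction, each $P_t$ has a parse
tree $T_t$, of depth $d=O(N)$; take $T_N=T_0$. Lemmas \ref{graft} and
\ref{same} give $F_{T_t}\gamma_t\sim v_tF_{T_{t-1}}$, where $v_t$ is a word
over $\Gamma_V$ of length $\le2^{O(N)}$. Hence
$F_{T_0}w\sim v_N\ldots v_1F_{T_0}$. The word $v_N\ldots v_1$ is trivial in
$V$, so its area is polynomial in its length. \eop

\section{The Dehn function of {\boldmath $nV$} and Extended Frege proofs}

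From now on $n\ge3$, $G=nV$, and $\Gamma$ is as in (\ref{gens}). Every
generator leaves some stack untouched.

\medskip
\noindent{\bf Conventions:} A parameter $m$ bounds the size of the data:
lengths of words and boxes, sizes of trees and circuits, and depths of bit
positions. ``Fixed'' and ``bounded'' mean independent of $m$. We write
$x\approx y$ if the area of $xy^{-1}$ is polynomial in $m$. From Lemma
\ref{slp} on, the bound allowed is $p(m+\ef(p(m)))$ for a polynomial $p$.
Words $x,y$ {\em commute cheaply} if $xy\approx yx$. In an implication
between such relations, the area grows by at most a constant factor and a
polynomial summand. In inductions the areas of the steps add up. There are
two exceptions, in Lemmas \ref{gates} and \ref{slp}, and those inductions
have logarithmic depth.

\medskip
\noindent{\bf Outline of the proof of the upper bound:}

\noindent 1. Relations among boundedly many gates have polynomial area
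(subsection 6.1).

\noindent 2. We set up rules for showing, with small area, that two words
agree on a box (6.2).

\noindent 3. Extended Frege proofs show this for any two circuits that agree
on a box (6.3).

\noindent 4. It follows that a trivial word commutes cheaply with all
generators (6.4).

\noindent 5. A doubling argument then shows that a trivial word has small
area (6.5).

\subsection{Gates}

A {\em wire} is a bit position in one of the stacks. The shifts permute the
wires. They generate Houghton's group $H_n$, which is finitely presented for
$n\ge3$ \cite{Brown}. A {\em block word} is a product of boundedly many
powers of shifts.

A {\em gate} applies a permutation to the values of boundedly many wires. We
represent it by a word $hfh^{-1}$. Here $f$ is a fixed word over $\Gamma_V$
that permutes the values of the top wires of stack 1, and the block word
$h^{-1}$ brings the wires of the gate to those positions. With three stacks
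available, $h^{-1}$ can be chosen to move only the wires of the gate and
wires above them. A {\em circuit} is a product of gates.

Let $e\in\mathbb N^n$ and $\gamma\in\Gamma$. Put
$\gamma^{[e]}=h^{-1}\gamma h$, where the block word $h$ moves the top $e_i$
wires of each stack $i$ touched by $\gamma$ onto an untouched stack. We use
the same $h$ for generators that touch the same stacks. Extending to words,
$x^{[e]}$ acts like $x$ below the top $e_i$ wires of each stack. After free
reduction, this operation takes block words to block words and gates to
gates. We write $x^{[k]}$ when $e=(k,0,\ldots,0)$.

\begin{lem}\label{gates}{\bf (local relations).}
If a product of boundedly many gates and block words is trivial in $G$, then
it is $\approx1$.
\end{lem}
\pf We first treat block words. Think of the wires as particles; each letter
moves one particle. Given a positive multiplicity for each particle, the
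{\em cable} of a word is obtained by raising each letter to the multiplicity
of the particle it moves. Thus each particle is replaced by a block of
particles. The orientation of a block depends only on whether it is on stack
1. So the cable of a trivial word is trivial.

Cabling respects free reduction. It takes a conjugate of a relator of $H_n$
to a conjugate of a cable of that relator. With multiplicities $\le2$ there
are only finitely many cables of relators, so areas in $H_n$ grow by at most
a constant factor $C$. Multiplicities $\le2^j$ are obtained in $j$ such
rounds, at the cost of a factor $C^j$. A power of a shift cuts a stack in one
place only. So a trivial block word moves boundedly many unbroken blocks, and
it is a cable of a trivial word of bounded length. Its area is therefore
polynomial.

Next, suppose a block word $h$ fixes the top $r$ wires of stack 1, with $r$
bounded. Delete the letters that move these particles, obtaining a block word
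$h'$. Then $h=h'^{[r]}$ in $H_n$, so $h\approx h'^{[r]}$. Hence $h$ commutes
cheaply with any fixed gate on these $r$ wires, since each $\sigma_i^{[r]}$
commutes with it. Thus the word $hfh^{-1}$ of a gate does not depend on the
choice of $h$, up to $\approx$.

In the given product we can now move all block words to the right. The
resulting block word permutes only wires of the gates. Conjugate by a block
word that brings all these wires to the top of stack 1. Every factor becomes
$\approx$ to one of finitely many words, and a fixed relation remains. \eop

\subsection{Words that agree on a box}

For $a\in A_{\e,n}$ fix a word $\mu_a$ that carries $0,1$ to $a,\bar a$, and
a word $\lambda_a$ that carries $0,10,11$ to $0a,0\bar a,1$. We take $\mu_0$
empty and $\lambda_0$ over $\Gamma_V$. For a box $u=a_1\ldots a_r$, spelled
over $A_{\e,n}$ with $r\ge1$, put
\[ \kappa(u)=\mu_{a_1}\lambda_{a_2}\ldots\lambda_{a_r}. \]
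This word carries $0$ to $u$.

A word {\em tracks} $u$ to $u'$ if it is a product of factors of bounded
length that carry $u$ step by step to $u'$, each factor acting by replacing a
bounded initial factor of the current box. For example, $\kappa(u)$ tracks
$0v$ to $uv$, and a gate tracks every box that specifies all its wires. We
also note:

\smallskip
\noindent$(\dagger)$ \ If $u\ne v$ are leaves of a parse tree, and $u$ is
spelled along the tree, then $\kappa(u)^{-1}$ tracks $v$ to a box that begins
with $1$.

\begin{lem}\label{track}{\bf (tracking).}
If $g$ tracks $u$ to $u'$, then $g\,\kappa(u)\approx\kappa(u')\,\theta_1(y)$
for a word $y$ of polynomial length. This holds for all spellings of $u$ and
$u'$.
\end{lem}
\pf For a fixed word $y$ put $y_0=y$ and
$y_r=\lambda_0^{1-r}\theta_1(y)\lambda_0^{r-1}$ for $r\ge1$. We claim that
$\theta_1(y_r)\approx y_{r+1}$. For $r\ge1$ we have
$\theta_1(y_r)\approx Y\theta_1(y)Y^{-1}$, where
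$Y=\theta_1(\lambda_0)^{1-r}\lambda_0^{-1}$. Both $Y$ and $\lambda_0^{-r}$
lie in $V$ and carry $1$ to $1^{r+1}$. By the facts about $V$ in section 2,
$Y\approx\lambda_0^{-r}\theta_0(v)$ with $v$ of polynomial length. Since
$\theta_0(v)$ commutes letterwise with $\theta_1(y)$, the claim follows.

Letterwise,
$\lambda_a^{-1}\theta_1(x)\lambda_a\approx\lambda_0^{-1}\theta_1(x)\lambda_0$
for every word $x$. With the claim, this gives
$\lambda_a^{-1}y_r\lambda_a\approx y_{r+1}$ for $r\ge1$. So for any product
$\Lambda$ of $r$ words $\lambda_a$,
\begin{equation}\label{push}
\theta_1(y)\,\Lambda\approx\Lambda\,\theta_1(y_r).
\end{equation}

Two fixed words that agree on $[0]$ differ by a right factor $\theta_1(y)$,
with $y$ fixed. This applies when we exchange two adjacent bits of different
coordinates in a spelling. It also applies to $\gamma\kappa(p)$ and
$\kappa(q)$, when a factor $\gamma$ of $g$ carries a bounded box $p$ to $q$.
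So for each factor of $g$ we respell the current box to begin with $p$, and
then replace $\gamma\kappa(p)$ by $\kappa(q)$. After each of these
polynomially many moves, (\ref{push}) takes the error $\theta_1(y)$ to the
right end. \eop

The following definition is a quantitative form of the commutation test of
\cite{BinV}. Let $\zeta$ be a fixed word for the transposition $(00\ \,10)$.

\begin{defn}
We write $g\equiv h$ if $\theta_0(h^{-1}g)$ commutes cheaply with $\zeta$.
For a box $u\ne(\e,\ldots,\e)$ we write $g\equiv_uh$ if
$g\,\kappa(u)\equiv h\,\kappa(u)$.
\end{defn}
The relation $g\equiv_uh$ implies that $g$ and $h$ agree on $[u]$. Also,
$\equiv_0$ is $\equiv$, and $g\,\theta_1(y)\equiv g$ letterwise. Hence, by
Lemma \ref{track}, the spelling of $u$ does not matter.

\begin{lem}\label{rules}{\bf (rules).}

\noindent{\rm(R1)} The relation $\equiv_u$ is an equivalence that contains
$\approx$ and is preserved by multiplication on the left. So for each $g$,
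the words $x$ with $xg\equiv_ug$ are closed under products and inverses.

\noindent{\rm(R2)} If $f$ tracks $u$ to $u'$, then
$f\kappa(u)\equiv\kappa(u')$. Hence $g\equiv_{u'}h$ iff $gf\equiv_uhf$, and
two words that track $u$ to the same box are $\equiv_u$.

\noindent{\rm(R3)} If $g\equiv_uh$, then $g\equiv_{uv}h$.

\noindent{\rm(R4)} If $g\equiv_{uv}h$ for all leaves $v$ of a parse tree,
then $g\equiv_uh$.

\noindent{\rm(R5)} For every word $x$,
$\ x^{[|u|]}\kappa(u)\equiv\kappa(u)\theta_0(x)$. If $g\equiv_uh$, then
$g\,x^{[|u|]}\equiv_uh\,x^{[|u|]}$.

\noindent{\rm(R6)} $x\equiv_u1$ \ iff \ $\theta_0(x)\equiv_{0u}1$ \ iff \
$x^{[|v|]}\equiv_{vu}1$.

\noindent{\rm(R7)} A gate that fixes $[u]$ pointwise is $\equiv_u1$.
\end{lem}
\pf (R1) is immediate, and (R2) follows from Lemma \ref{track}. For (R3) and
(R4) put $z=\kappa(u)^{-1}h^{-1}g\kappa(u)$. Note that $\theta_0(z)$ commutes
letterwise with all words $\theta_1(y)$. Let
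$\zeta'=\theta_0(\lambda_0)\,\zeta\,\theta_0(\lambda_0)^{-1}$, which
represents $(000\ \,10)$.

(R3) We have $(000\ \,11)=\zeta\,(100\ \,11)\,\zeta$, and conjugating this by
$(10\ \,11)$ gives $\zeta'$. So $\theta_0(z)$ commutes cheaply with $\zeta'$.
It also commutes cheaply with
$\theta_{00}(\kappa(v))\approx\zeta\,\theta_{10}(\kappa(v))\,\zeta$. Hence
$zf\equiv f$ for $f=\theta_0(\kappa(v))\lambda_0$. Since $f$ tracks $0$ to
$0v$, and $\kappa(u)$ tracks $0v$ to $uv$, (R2) applies.

(R4) Suppose $g\equiv_{ua}h$. Then $\theta_0(z)$ commutes cheaply with
$(00a\ \,10)$. Conjugating by $\theta_1(\lambda_a)$, it commutes cheaply with
$(00a\ \,10a)$. Now $\zeta=(00a\ \,10a)(00\bar a\ \,10\bar a)$. So the areas
for two children add up, with a polynomial summand. Use induction on the
tree.

(R5) First, $g\equiv h$ implies $g\,\theta_0(x)\equiv h\,\theta_0(x)$, with
only a polynomial summand. Indeed, $\theta_{00}(x)\theta_{10}(x)$ commutes
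letterwise with $\zeta$, and $\theta_{10}(x)$ commutes letterwise with
$\theta_0(h^{-1}g)$. If $x$ is a generator with a table entry $p\mapsto q$,
both sides of the first formula track $0p$ to $uq$. So that formula holds for
generators, by (R2) and (R4). It extends to words by induction, using the
implication just proved. The second statement follows from the formula and
that implication.

(R6) Conjugate by a fixed element that carries $0$ to $00$ and $10$ to $10$.
This turns $\theta_0(x)$ into $\theta_{00}(x)$ and $\zeta$ into $\zeta'$. So
$x\equiv1$ iff $\theta_0(x)\equiv_{00}1$. Apply this to
$\kappa(u)^{-1}x\kappa(u)$, and note that $\theta_0(\kappa(u))$ tracks $00$
to $0u$. This gives the first equivalence. For the second, restrict the
formula $x^{[|v|]}\kappa(v)\equiv\kappa(v)\theta_0(x)$ to $0u$ by (R3).

(R7) By Lemma \ref{gates} and (R5), we may conjugate the gate by $h^{[|u|]}$
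for a block word $h$. So we may assume that its wires outside $u$ are the
first $r$ wires of stack 1 below $u$. Then it tracks $uy$ to itself for each
$y\in A^r$. Apply (R2) and (R4). \eop

\subsection{Circuits that agree on a box}

A wire is {\em clean} on $u$ if $u$ specifies the value 0 for it. By (R6), to
prove a relation $\equiv_u$ between circuits we may add new clean wires on
top of stack 1. A circuit is {\em straight-line} on $u$ if its $j$th gate
adds, modulo 2, a function $\phi_j$ to a wire $y_j$. Here the $y_j$ are
distinct clean wires, and $\phi_j$ depends on boundedly many wires other than
$y_j,y_{j+1},\ldots\,$.

\begin{lem}\label{slp}
Let $K$ be straight-line on $u$, and let the gate $f$ fix $K([u])$ pointwise.
Then $fK\equiv_uK$.
\end{lem}
\pf Add two new clean wires $z_1,z_2$. A {\em condition} $\beta$ is a
predicate on boundedly many of the other wires. Let $N_{\beta,z}$ be the gate
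that complements $z$ where $\beta$ fails. Call $\beta$ {\em verified} if
$N_{\beta,z}K\equiv_uK$ for $z=z_1$ and $z=z_2$. The {\em equations} of $K$
are the conditions $y_j=\phi_j$, together with the values that $u$ specifies
for wires other than the $y_j$. We make three observations.

(a) {\em The equations are verified.} For $\beta=(y_j=\phi_j)$, move
$N_{\beta,z}$ to the right through $K$, by Lemma \ref{gates}. It commutes
with all gates except the $j$th, which turns it into ``add $y_j$ to $z$''.
That gate is removed by (R7). For the other equations, the gate commutes with
$K$ and is removed by (R7).

(b) {\em Suppose $\beta$ is verified, and a gate $g$ moves only points where
$\beta$ fails. If $g$ does not involve both $z_1$ and $z_2$, then
$gK\equiv_uK$.} Let $z$ be the wire not involved. Write $g^z$ for the gate
that applies $g$ where $z=1$. By Lemma \ref{gates}, $K^{-1}g^zK$ is $\approx$
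to the product of the gates $h^z$, as $h$ runs through the gates of
$K^{-1}gK$. Each of these is removed by (R7), so $g^zK\equiv_uK$. Finally,
$g\approx N_{\beta,z}\,g^z\,N_{\beta,z}\,g^z$, and (R1) applies.

(c) {\em A condition $\beta$ that follows from boundedly many verified
conditions $\beta_1,\ldots,\beta_s$ is verified.} Indeed, $N_{\beta,z}$ is
the product over $i$ of the gates that complement $z$ where $\beta$ fails and
$\beta_i$ is the first premise to fail. Apply (b) to each of them.

Rule (c) multiplies areas by a constant. So we need a derivation of
logarithmic depth, and we obtain one by binary search, as in \cite{PB}.

Let $\beta$ be the condition ``$f$ fixes the point''. The equations of the
wires in $K$ and $f$ imply $\beta$. This implication is a tautology of size
polynomial in $m$; take a shortest Extended Frege proof of it. Extend $K$ to
a straight-line circuit $K'$ with a new clean wire for every subformula in
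the proof. An extension atom gets the value of its defining formula, and any
other new atom gets the value 0. Append to the proof the equations, their
partial conjunctions, and finally $\beta$. Let $\ell_1,\ldots,\ell_S$ be the
wires of the lines. Each condition $\ell_j=1$ follows from boundedly many
equations of $K'$ and boundedly many earlier conditions $\ell_i=1$.

Add to $K'$ the wires $p_0=1$ and $p_j=p_{j-1}\wedge\ell_j$. For $i\le j$,
derive $p_j\to p_i$ in depth $O(\log S)$ by halving the interval $[i,j]$.
Then derive $p_{j-1}\to\ell_i$ for $i<j$, and from these $p_{j-1}\to p_j$.
Halving again gives $p_0\to p_S$, and hence $\beta$. The total depth is
$O(\log S)$. So $\beta$ is verified for $K'$, with area polynomial in $m$ and
the size of the proof.

The gates $N_{\beta,z}$ commute with the gates added to $K$. So $\beta$ is
verified for $K$, and (b) finishes the proof. \eop

\begin{lem}\label{circ}{\bf (circuits).}
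If two circuits agree on $[u]$, then they are $\equiv_u$.
\end{lem}
\pf It suffices to treat a circuit $P=f_s\ldots f_1$ that fixes $[u]$
pointwise. Let $W$ be its set of wires. Add clean copies $W_0,\ldots,W_s$ of
$W$, occupying $k$ wires. Until further notice, $\equiv$ stands for
$\equiv_{0^ku}$. Let the circuit $C$ add $W$ to $W_0$. Let $K$ consist of
$C$, followed by gates that add $f_j(W_{j-1})$ to $W_j$ for $j=1,\ldots,s$.
Both $C$ and $K$ are straight-line.

Let the circuit $X_j$ add $W_0+W_j$ to $W$, with $X_0$ empty. By Lemma
\ref{gates}, $X_j^{-1}f_jX_{j-1}$ is $\approx$ to a product of gates on
disjoint sets of wires: one for the wires of $f_j$ and their copies, and one
for each other wire of $W$ and its copies. Each of these gates fixes the
image of the box under $K$ pointwise. So does each gate of $X_s$, because $P$
fixes $[u]$. By Lemma \ref{slp} and induction, $PK\equiv X_sK\equiv K$. The
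gates of $K$ that follow $C$ commute with $P$, so $PC\equiv C$.

Let $P'=f_s'\ldots f_1'$ be the circuit $P$ acting on $W_0$, and let $E$
exchange $W$ and $W_0$. Lemma \ref{slp} gives $EC\equiv C$. Since
$P'\approx EPE$, we obtain $PP'C\equiv C$.

On the other hand, $C^{-1}f_jf_j'Cf_j^{-1}$ is $\approx$ to a single gate
that fixes $[0^k]$ pointwise. By (R7), $f_jf_j'C\equiv_{0^k}Cf_j$. By (R5)
and induction, $PP'C\equiv_{0^k}CP$. After restricting by (R3), we have
$CP\equiv C$, so $P\equiv1$. Remove the added wires by (R6). \eop

If a circuit carries $u$ to $u'$, then it agrees on $[u]$ with a product of
{\sc not} gates that tracks $u$ to $u'$. So, by Lemma \ref{circ}, such
circuits may from now on be used as steps in (R2).

We also use the fact that a transposition of two boxes with equal length
vectors is a circuit of polynomial size. It is conjugate, by {\sc not} and
controlled-{\sc not} gates, to a multiply controlled {\sc not}. The latter is
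a product of linearly many Toffoli gates, using borrowed wires of arbitrary
content \cite[Lemma 7.2]{Gates}.

\begin{lem}\label{cases}{\bf (case distinction).}
Let $L$ be a set of leaves of a parse tree, and suppose $g\equiv_vh$ for all
$v\in L$. If a circuit $C$ maps $[u]$ into $\bigcup_{v\in L}[v]$, then
$gC\equiv_uhC$.
\end{lem}
\pf Put $x=h^{-1}g$. For $v\in L$, spelled along the tree, let
$\zeta_v=Y\zeta Y^{-1}$ with $Y=\theta_1(\kappa(v))\theta_0(\kappa(v))$. This
word represents $(0v\ \,1v)$, and it commutes cheaply with $\theta_0(x)$. So
with $F=\nu\prod_{v\in L}\zeta_v$ we have
\[ \theta_0(x)\approx F^{-1}\,\theta_1(x)\,F. \]
The element $F$ complements the top bit of $by$, for $b\in A$, iff $y$ lies
in no box of $L$. Let $F'$ be a circuit for this element. By $(\dagger)$, $F$
tracks $0v$ for every leaf $v$ of the tree. Hence $F\equiv F'$, by (R2) and
(R4).

By (R5), (R3) and Lemma \ref{circ},
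$\ FC^{[1]}\equiv_{0u}F'C^{[1]}\equiv_{0u}C^{[1]}$. Since
$\theta_1(x)\equiv1$, we also have $\theta_1(x)C^{[1]}\equiv_{0u}C^{[1]}$. By
(R1), $\theta_0(x)C^{[1]}\equiv_{0u}C^{[1]}$. Finally,
$C^{[1]}\equiv\theta_0(C)$ by (R5), and (R6) gives $xC\equiv_uC$. \eop

\subsection{Trivial words commute cheaply with the generators}

A general word changes the stack heights in a way that depends on the input.
We turn it into a circuit by recording the change in a counter and padding
with zeros.

\begin{lem}\label{padding}
If $w$ is trivial, then $\theta_0(w)\equiv1$.
\end{lem}
\pf If an element carries $p$ to $q$, its {\em degree} on $[p]$ is
$|q|-|p|\in\mathbb Z^n$. Let $d_t(x)$ be the degree of $w_t$ at the point
$w_t^{-1}(x)$. It lies in $I=[-cN,cN]^n$, and a Boolean circuit of polynomial
size computes it from the top bits of $x$.

Put $k$ clean wires on top of stack 1. Some of them, excluding the first and
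the last, form a binary counter. For $d\in[-c(N+1),c(N+1)]^n$ let
$v_d\in A^k$ have counter value $d$ and zeros elsewhere, with $v_0=0^k$. We
compute, copy and uncompute \cite{Ben}. For a polynomial $k$ this gives
circuits $C_t$, not involving the first wire, with
\[ C_t(0^kx)=v_{d_t(x)}\,x. \]
Since $d_0=d_N=0$, we take $C_0$ and $C_N$ empty.

Let $z_d$ be the tuple of zero strings of lengths $c(N+1)-d_i$. Write
$v_d=v_d'0$, and put
\[ \Psi=\prod_d\kappa(v_d')\ \theta_0(\kappa(0z_d))\ \kappa(v_d')^{-1}. \]
By $(\dagger)$, $\Psi$ tracks $v_d$ to $v_dz_d$ for every $d$.

Fix $t$ and let $\gamma=\gamma_t$. For a table entry $p\mapsto q$ of $\gamma$
and $d\in I$, put $d'=d+|q|-|p|$. The boxes $v_dz_dp$ and $v_{d'}z_{d'}q$
have equal length vectors. There is one circuit $B_t$ that carries the former
to the latter for all $d$ and $p$. It transposes each source box with its
target, the first bit of the target being changed to 1, and then applies
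$\nu$. We claim that
\begin{equation}\label{step}
\Psi\,C_t\,\gamma^{[k]}\ \equiv_{0^k}\ B_t\,\Psi\,C_{t-1}.
\end{equation}

By (R4) it suffices to prove this on $0^kp$, for one entry $p\mapsto q$.
Choose tuples of zeros $r,r'$ with $|r|+|p|=|r'|+|q|$. Let $s=\kappa(0r)$ and
$s'=\kappa(0r')$; these words insert $r$, respectively $r'$, below a leading
0. As for $B_t$, there is a circuit $D$ that carries $s(v_dp)$ to
$s'(v_{d'}q)$ for all $d\in I$. Let $E$ be a product of {\sc not} gates that
carries $s(0^kp)$ to $s'(0^kq)$.

By (R5), $sC_{t-1}\equiv C_{t-1}'s$ and $s'C_t\equiv C_t's'$, where
$C_{t-1}'$ and $C_t'$ are the same circuits moved to deeper wires. With (R2)
and (R3) this gives
\[ s'C_t\gamma^{[k]}\equiv_{0^kp}C_t'E\,s,\qquad
   DsC_{t-1}\equiv_{0^kp}DC_{t-1}'\,s. \]
We have $d_t(qx)=d_{t-1}(px)+|q|-|p|$. So the circuits $C_t'E$ and
$DC_{t-1}'$ agree on the box $s(0^kp)$. By Lemma \ref{circ} and (R2),
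\[ \Psi C_t\gamma^{[k]}\ \equiv_{0^kp}\ (\Psi s'^{-1}Ds)\,C_{t-1}. \]
For every $d\in I$, both $\Psi s'^{-1}Ds$ and $B_t\Psi$ track $v_dp$ to
$v_{d'}z_{d'}q$. The boxes $v_dp$ are leaves of a parse tree of polynomial
size, and $C_{t-1}$ maps $[0^kp]$ into their union. So Lemma \ref{cases}
proves (\ref{step}).

Multiply (\ref{step}) on the right by $w_{t-1}^{[k]}$, using (R5). Induction
on $t$ gives $\Psi w^{[k]}\equiv_{0^k}B_N\ldots B_1\Psi$. Since $w$ is
trivial, the circuit $B_N\ldots B_1$ fixes $[v_0z_0]$ pointwise. By Lemma
\ref{circ} and (R2), $\Psi w^{[k]}\equiv_{0^k}\Psi$. So
$w^{[k]}\equiv_{0^k}1$, and (R5) gives $\theta_0(w)\equiv1$. \eop

\begin{pro}\label{central}
Every trivial word $w$ commutes cheaply with all words. Moreover,
$w\approx\theta_0(y)$ for a trivial word $y$ of polynomial length.
\end{pro}
\pf The word $w$ tracks any $u\in nA^{cN}$ to itself. By Lemma \ref{track},
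$w\approx\kappa(u)\theta_1(y)\kappa(u)^{-1}$, where $y$ is trivial and has
polynomial length. For fixed proper boxes $p$, the words $\theta_p(y)$ are
letterwise conjugate to each other, by Lemma \ref{ext}. So it suffices to
show that $\theta_{00}(y)$ commutes cheaply with each generator $\gamma$.

Lemma \ref{padding} gives $\theta_{00}(y)\approx\theta_{10}(y)$. Let $p$ be a
fixed box whose first coordinate has length $\ge2$. It is disjoint from one
of $00$ and $10$. Conjugate by an element that fixes that box pointwise and
carries the other one to $p$. This gives $\theta_p(y)\approx\theta_{00}(y)$.
Now $\gamma$ carries some such box $p$ to another such box $q$, and
$\gamma\theta_p(y)\gamma^{-1}\approx\theta_q(y)$ letterwise. \eop

\subsection{The area of a trivial word}

By Proposition \ref{central}, in a conjugation or a commutator we may replace
a word by any other word of polynomial length for the same element.

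Let $\Delta$ be the substitution
$\gamma\mapsto\theta_0(\gamma)\theta_1(\gamma)$; so $\Delta(g)(bx)=b\,g(x)$
for $b\in A$. For a code $P$ define $\rho_P\in G$ by $\rho_P(bpx)=pbx$, for
$p\in P$ and $b\in A$. If $g$ carries the boxes of $P$ to those of $P'$, then
\begin{equation}\label{rho}
g\,\rho_P=\rho_{P'}\,\Delta(g).
\end{equation}
We use this to compare $w$ with its double $\Delta(w)$, in the manner of an
Eilenberg swindle.

\begin{pro}\label{area}
Every trivial word $w$ is $\approx1$.
\end{pro}
\pf By Proposition \ref{central} we may assume $w=\theta_0(y)$. Then
$\theta_0(w)$ and $\theta_1(w)$ are letterwise conjugate to $w$, hence
$\approx w$. So $\Delta(w)\approx w^2$.

Let $N=|w|$, $P_0=nA^{cN}$ and $P_t=w_t(P_0)$. Let $Q_0$ be a block word for
$\rho_{P_0}$, and put $Q_t=w_tQ_0\Delta(w_t)^{-1}$. By (\ref{rho}), $Q_t$
represents $\rho_{P_t}$. Put $M=2cN+1$, and let $\rho$ be a block word for
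$\rho_{nA^M}$. Call a word {\em shallow} if it carries the boxes of $nA^M$ to
each other. All $Q_t$ are shallow. For a shallow word $Q$, the word
\[ e(Q)=Q\,\rho\,\Delta(Q)^{-1}\rho^{-1} \]
is trivial, by (\ref{rho}). So it commutes cheaply with all words, and hence
$e(QR)\approx e(Q)\,e(R)$ for shallow $Q,R$.

\smallskip
\noindent{\it Claim:} $e(Q_t)\approx e(Q_{t-1})$.
\smallskip

Let $\gamma=\gamma_t$ have the table $P\to P'$. Let $\pi,\pi'$ be fixed words
for $\rho_P,\rho_{P'}$. Put $R=Q_{t-1}\pi^{-1}$ and $R'=\gamma R\gamma^{-1}$.
By (\ref{rho}), $Q_t\approx R'\pi'$. The elements $\pi$, $\pi'$,
$\Delta(\pi)$, $\Delta(\pi')$ are gates, so $e(\pi)\approx e(\pi')\approx1$
by Lemma \ref{gates}. It remains to compare $e(R)$ and $e(R')$.

The code $P_{t-1}$ refines $P$. So the shallow word $R$ maps each box of $P$
onto itself. Similarly, $R'$ is shallow and maps each box of $P'$ onto
itself. Let
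\[ \hat\rho=\Big(\prod_{p\in P}\theta_p(\rho)\Big)\pi,\qquad
   \hat\rho'=\gamma\,\hat\rho\,\Delta(\gamma)^{-1}. \]
These words represent $\rho_{P\cdot nA^M}$ and $\rho_{P'\cdot nA^M}$. Define
$\hat e$ and $\hat e'$ like $e$, with $\hat\rho$ and $\hat\rho'$ in place of
$\rho$. Then $\hat e(R)$ is trivial, and $\hat e'(R')$ is freely equal to
$\gamma\,\hat e(R)\,\gamma^{-1}$. So $\hat e'(R')\approx\hat e(R)$.

To prove $\hat e(R)\approx e(R)$, we show that $\rho^{-1}\hat\rho$ commutes
cheaply with $\Delta(R)$. On a point $bx$ with $x\in[p]$, $p\in P$, the
element $\rho^{-1}\hat\rho$ cyclically permutes $b$ and the bits
$M+1,\ldots,M+|p_1|$ of $x_1$. Let $J$ be the group of gates that apply an
even permutation, depending on $p$, to the $2^{c+3}$ values of $b$ and the
bits $M+1,\ldots,M+c+2$ of $x_1$. It is a perfect group of bounded order. It
contains $\rho^{-1}\hat\rho$, since that element leaves one of these wires
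untouched. Every element of $J$ commutes with $\Delta(R)$ in $G$. By
Proposition \ref{central}, the map $j\mapsto[\Delta(R),j]$ is multiplicative
on $J$ up to $\approx$, and its values commute cheaply. Since $J$ is perfect,
these values are $\approx1$.

In the same way, $\hat e'(R')\approx e(R')$. This proves the Claim.

\smallskip
Finally, $Q_N\approx Q_0\,w\,\Delta(w)^{-1}\approx Q_0\,w^{-1}$. The Claim
gives $e(Q_0)\approx e(Q_N)\approx e(Q_0)\,e(w^{-1})$. Therefore
$1\approx e(w^{-1})\approx w^{-1}\Delta(w)\approx w$. \eop

\subsection{From areas to Extended Frege proofs}

We use Cook's theorem \cite{Cook}: Extended Frege polynomially simulates
every propositional proof system whose soundness is provable in PV. Here PV
is the theory of polynomial-time functions, with induction of polynomial
length.

\medskip
\noindent{\bf Proof of Theorem \ref{Tef}:} The first inequality is
Proposition \ref{area}.

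For the second, let $\varphi$ be a formula of size $\le m$. On stack 1 take
$k$ work wires, then two wires that form a register with values $1,2,3,4$,
and then one wire for each variable. Let $K$ be a straight-line circuit on
$0^k$ that evaluates $\varphi$ in the work wires. Let $g=K^{-1}fK$, where the
gate $f$ exchanges the register values 1 and 2 if the output wire holds 0.
Let $g'=\kappa(0^k)\theta_0(f')\kappa(0^k)^{-1}$, where $f'$ exchanges the
values 2 and 3 of the top two wires.

The commutator $w_\varphi=[g,g']$ has polynomial length. Since $g$ changes
only the register, $w_\varphi$ fixes all points outside $[0^k]$. On $[0^k]$
it applies a 3-cycle to the register exactly where $\varphi$ is false. So
$w_\varphi$ is trivial iff $\varphi$ is a tautology.

Define a proof of $\varphi$ to be a sequence of words from $w_\varphi$ to the
empty word. Each step inserts or deletes a relator, the inverse of a relator,
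or a word $\gamma\gamma^{-1}$. By van Kampen's lemma, a tautology has such a
proof of size polynomial in $m+\delta_{nV}(|w_\varphi|)$.

It remains to prove the soundness of this system in PV. Suppose we are given
a proof of $\varphi$ and a falsifying assignment. Form a tuple $u$ from
$0^k$, the register value 1 and the assignment. Pad it with zeros, so that
every word of the proof can be evaluated on $u$ letter by letter. This
evaluation is a polynomial-time function.

Induction on the exponents shows that powers of shifts move blocks, so that
gate words act as gates, and that $\kappa(0^k)$ carries $0$ to $0^k$.
Induction on the gates of $K$ then gives $w_\varphi(u)\ne u$. Each relator
and each word $\gamma\gamma^{-1}$ fixes all sufficiently long tuples, by a
finite check. So, by induction along the proof, all its words take the same
value on $u$. The empty word takes the value $u$, a contradiction. All these
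inductions have polynomial length and concern polynomial-time predicates, so
Cook's theorem applies. \eop

\noindent{\bf Remark on the difference between {\boldmath $2V$} and
{\boldmath $3V$}:} The words of Proposition \ref{lower} say that two distant
{\sc not} gates commute. By Lemma \ref{gates} they have polynomial area as
soon as a third stack is available. The shifts then generate a finitely
presented group, in which cabling replaces one wire by many at polynomial
cost. With two stacks the computations are planar. This makes the word
problem easier, but proving that the two gates commute takes exponentially
many relators.

\end{document}
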